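\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\codim}{\mathrm{codim}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Strata of curves in large characteristic]{Newton and Ekedahl-Oort strata of curves\\ in large characteristic}
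\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the characteristic be large compared with $g$. We show that every Newton or Ekedahl-Oort stratum of codimension at most $g-1$ meets $\cM_g$ in the expected dimension, and that the Torelli morphism is transversal to all Ekedahl-Oort strata outside a locus of codimension $g-1$. This range is sharp up to $O(\sqrt g)$. We also show that every component of the supersingular locus of $\cM_5$ and of $\cM_6$ has dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $g\geq 2$. We write $\cM_g$ and $\cA_g$ for the moduli spaces over $\Fbar_p$ of smooth genus-$g$ curves and of principally polarized abelian varieties of dimension $g$, and $j:\cM_g\to\cA_g$ for the Torelli morphism. The isogeny class of $A[p^\infty]$ defines the \textit{Newton stratification} of $\cA_g$, and the isomorphism class of $A[p]$ defines the \textit{Ekedahl-Oort stratification}.

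For a stratum $\sigma$ of either kind, let $c(\sigma)$ be its codimension in $\cA_g$. These numbers are known by \cite{oortEO} and \cite{oortNP}. For example, the supersingular locus $\cS_g$ has dimension $\lfloor g^2/4\rfloor$, so
$$c(\cS_g)=\left\lfloor (g+1)^2/4\right\rfloor .$$
As $\cA_g$ is smooth, each irreducible component of $j^{-1}(\sigma)$ has codimension at most $c(\sigma)$ in $\cM_g$. We say that it has the \textit{expected dimension} when equality holds. We would like to know when that happens.

Faber and van der Geer \cite{fvdg} proved that the $p$-rank strata, whose codimensions are at most $g$, always have the expected dimension. For the finer strata, the results in the literature mostly concern generic invariants of $p$-rank strata or curves of small genus; see \cite{achterpries}, \cite{zhou} and the survey \cite{pries}. For $g=4$, Dragutinovi\'c \cite{drag} showed that the supersingular locus is pure of dimension three when $p=2$, and Harashita \cite{harashita} found that dimension for the components through a non-hyperelliptic superspecial curve. Urbanik and Yang \cite{uy} showed that for $g\geq16$ the positive-dimensional families of supersingular Jacobians, taken over all $p$, are not Zariski dense in the Torelli locus over $\Z$.

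Here we fix $g$ and let $p$ be large. We show in Theorem \ref{thm:dim} that every component $Z$ of every $j^{-1}(\sigma)$ satisfies
$$\codim_{\cM_g} Z\ \geq\ \min\{c(\sigma),\,g-1\}.$$
Thus all strata with $c(\sigma)\leq g-1$ have the expected dimension. In Theorem \ref{thm:petri}, we show that $j$ is transversal to the Ekedahl-Oort strata outside a locus of codimension at least $g-1$. Corollary \ref{cor:deform} gives the analog for smooth curves of Grothendieck's conjecture on deforming Newton polygons, for $c(\sigma)\le g-2$. By Example \ref{ex:sharp}, the number $g-1$ cannot be replaced by one larger than $g+8\sqrt g+O(1)$.

The supersingular locus lies beyond this range. By a closer study, we show in Theorem \ref{thm:ss} that
$$\text{every component of } j^{-1}(\cS_g) \text{ has dimension three for } g=4,5,6$$
when $p$ is large. This locus is non-empty for $g=4$ by \cite{khs}, and for $g=5$ by \cite{genusfive}. We do not address non-emptiness for $g=6$.

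The idea of passing from jets in large characteristic to an Ax-Schanuel theorem over $\CC$ is that of Urbanik and Yang. To apply it with exact codimensions, we attach to every Newton stratum a horizontal flag whose Schubert cell is no larger than the stratum, using the semi-modules of de Jong, Oort \cite{djo} and Viehmann \cite{viehmann}. We then bound the exceptional subvarieties by multiplying differentials, as in \cite{cgt}.

We stress the limits of the method. It gives no explicit bound for $p$, so it says nothing about any one given characteristic, and in particular it does not contain the result of \cite{drag}. It also does not decide the dimension of the supersingular locus for $g\geq7$.

\section{Horizontal flags}
\label{sec:flags}

In this section, $p$ is odd, $Z$ is a smooth connected variety over $\Fbar_p$, and $A\to Z$ is an abelian scheme of relative dimension $g$ with a polarization of degree prime to $p$. Let $H=H^1_{dR}(A/Z)$, with its symplectic form, its Gauss-Manin connection $\nabla$, and its Hodge subbundle $E$. We freely replace $Z$ by a non-empty connected scheme \'etale over it.

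A \textit{horizontal flag} is a self-dual flag $\Phi$ of $\nabla$-stable subbundles of $H$ whose relative position to $E$ is constant. Its \textit{cell} at $z\in Z$ is the Schubert cell of Lagrangian subspaces of $H_z$ having the same relative position to $\Phi_z$ as $E_z$. The cotangent space of the Lagrangian Grassmannian at $E_z$ is $\Sym^2E_z$, and we write
$$Q_\Phi\subseteq \Sym^2E_z$$
for the conormal space of the cell. Since $\Phi$ is horizontal, the image of the Kodaira-Spencer map of $Z$ annihilates $Q_\Phi$.

\begin{lem}\label{lem:eo}
On an Ekedahl-Oort stratum $\sigma$, the canonical filtration is a horizontal flag $\Phi$, and $Q_\Phi$ is the conormal space of $\sigma$ in $\cA_g$.
\end{lem}

\begin{proof}
The canonical filtration is obtained from $0$ and $H$ by the operations $\Psi\mapsto F(\Psi^{(p)})$ and $\Psi\mapsto V^{-1}(\Psi^{(p)})$, which produce $\nabla$-stable subbundles. On each graded piece, $E$ induces either zero or everything. Hence the cell is the same as that of a final filtration, and it has dimension $\sum_{i=1}^g\nu(i)$, where $\nu$ is the final type. The stratum is smooth of this dimension; see \cite{oortEO} and \cite{evdg}. Its tangent space is contained in that of the cell, so the two coincide.
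\end{proof}

\begin{prop}\label{prop:np}
Assume that all fibers of $A$ have the Newton polygon of a stratum $\sigma$. Then there is a horizontal flag whose cell has codimension at least $c(\sigma)$.
\end{prop}

\begin{proof}
Let $K$ be a separable closure of the function field of $Z$. By \cite{zink} and \cite{oz}, the group $A[p^\infty]_K$ has a slope filtration, and each graded piece $X_\lambda$ is isogenous to a group defined over $\Fbar_p$. This gives a self-dual $\nabla$-stable filtration of $H$, in which the smaller slopes form the smaller subbundles. We refine it to a full flag.

Let $X_\lambda$ have height $n$ and dimension $d$, and put $d'=n-d$ and $m=\gcd(d,d')$. In the isocrystal of the constant group, choose a decreasing chain of lattices $(L_i)_{i\in\Z}$ with quotients of length one, such that
$$FL_i=L_{i+d}\quad\text{and}\quad pL_i=L_{i+n}.$$
Such a chain exists by the Dieudonn\'e-Manin classification. For $\lambda>1/2$, we use the dual of the chain for $1-\lambda$. For $\lambda=1/2$, we arrange that $L_i^\vee=L_{-i}$. To do so, take a self-dual superspecial lattice $L_0$ and a self-dual $\mathbb F_{p^2}$-rational full flag in the Hermitian space $L_0/FL_0$, and extend the resulting chain by powers of $F$.

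Let $M$ be the contravariant Dieudonn\'e module of $X_\lambda$ over $\overline K$. Each $L_i$ corresponds to a quasi-isogeny $\rho$ from $X_\lambda$ to a constant group $X_i$. The lattice $M\cap L_i$ belongs to the cokernel of $(p^r,-p^r\rho):X_\lambda\to X_\lambda\times X_i$ for $r\gg0$, and this cokernel is defined over $K$. By functoriality of the Dieudonn\'e crystal, the image of $M\cap L_i$ in $M/pM$ is defined over $K$ and is $\nabla$-stable. These images give our flag $\Phi$.

We now count. Put
$$\Gamma=\{i: M\cap L_i\neq M\cap L_{i+1}\},\qquad B=\Gamma\setminus(\Gamma+n).$$
The set $B$ indexes the steps of the flag on $M/pM$ and contains one element of each class modulo $n$. The Hodge subspace $VM/pM$ jumps at $B^+=B\cap(\Gamma+d')$, which has $d$ elements. Let $B^-=B\setminus B^+$. The rule
$$f(b)=b-d'\ \text{ on } B^+,\qquad f(b)=b+d\ \text{ on } B^-$$
defines a permutation of $B$. It is translation by $d$ modulo $n$, so it has $m$ cycles.

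For $(b,b')\in B^+\times B^-$, the map $f$ replaces $\delta=b-b'$ by $\delta-n$, and it preserves differences within $B^+$ and within $B^-$. The sum of $\lfloor|x-y|/n\rfloor$ over all pairs in $B$ is unchanged by $f$. Therefore, the number $I_\lambda$ of pairs with $\delta<0$ equals the number of pairs with $\delta>n$. The remaining pairs are the inversions of $f$, and there are at least $n-m$ of them. We get
$$I_\lambda\leq (dd'-n+m)/2 .$$

In the ordinary Grassmannian, the cell of $E$ has one coordinate for each pair consisting of a step where $E$ jumps and a lower step where it does not. So its dimension $I$ satisfies
\begin{equation}\label{eq:I}
I\leq\sum_{\lambda>\lambda'}d_\lambda d'_{\lambda'}+\sum_\lambda\frac{d_\lambda d'_\lambda-n_\lambda+m_\lambda}{2}.
\end{equation}
In the Lagrangian Grassmannian, the dimension is $(I+I_0)/2$, where $I_0$ counts the jumps of $E$ whose dual step is lower. A slope $\lambda>1/2$ contributes $d_\lambda$ to $I_0$, and a slope $\lambda<1/2$ contributes nothing.

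For $\lambda=1/2$, write $n=2s$. The step dual to $b$ is $n-1-b$, and we have $B^+-s=B^-=n-1-B^+$. So $B^+$ is stable under $b\mapsto n-1+s-b$. The condition $2b<n-1$ fails at a fixed point of this involution, and holds for at most one element of any other orbit. Hence
\begin{equation}\label{eq:I0}
I_0\leq\sum_{\lambda>1/2}d_\lambda+\lfloor s/2\rfloor .
\end{equation}

Lastly, let $\Delta$ be the set of lattice points $(x,y)$ on or above the Newton polygon with $y<x$ and $y<g$. By \cite{oortNP}, $\dim\sigma$ is the number of points of $\Delta$ with $x\leq g$. In the coordinates $(x-y,y)$, the points of $\Delta$ are the lower right corners of the unit squares in $[0,g]^2$ lying above a polygon with edges $(d'_\lambda,d_\lambda)$. Thus $\#\Delta$ is the right side of \eqref{eq:I}. The involution $(x,y)\mapsto(2g-x,y+g-x)$ preserves $\Delta$, and its number of fixed points is the right side of \eqref{eq:I0}. It follows that $(I+I_0)/2\leq\dim\sigma$.
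\end{proof}

In Section \ref{sec:ss}, we need a variant with endomorphisms.

\begin{lem}\label{lem:pel}
Assume that the fibers of $A$ are supersingular. Let $\cO\subseteq\End(A)$ be an order in a semisimple algebra, stable under the Rosati involution, with $\cO\otimes\Z_p$ a separable algebra. Let $T'$ be the space of $\cO$-linear tangent vectors to the Lagrangian Grassmannian at $E_z$. Then there is a horizontal flag whose cell has tangent space meeting $T'$ in dimension at most $\frac12\dim T'$.
\end{lem}

\begin{proof}
Keep the notation above, and let $N$ be the isocrystal. Among the $\cO$-stable lattices in the constant isocrystal with $F\Lambda=V\Lambda$ and $\Lambda\subseteq\Lambda^\vee$, choose a maximal one. Then $F\Lambda^\vee\subseteq\Lambda$. Indeed, if the least $r$ with $F^r\Lambda^\vee\subseteq\Lambda$ were at least $2$, then $\Lambda+F^{r-1}\Lambda^\vee$ would be a larger such lattice.

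The self-dual chain formed by the $F^i\Lambda^\vee$ and the $F^i\Lambda$ gives a horizontal flag as before. It also defines a valuation $v$ on $N$, equal to $i/2$ on $F^i\Lambda^\vee\setminus F^i\Lambda$ and to $i/2+1/4$ on $F^i\Lambda\setminus F^{i+1}\Lambda^\vee$. Note that $v(Vx)=v(x)+1/2$.

Let $\mathfrak l$ be the Lie algebra of the centralizer of $\cO$ in $\Sp(N)$, with the operator valuation, also denoted $v$. Both $v$ and the pair $(M,VM)$ determine facets in the building of this classical group \cite{bt}, and any two facets lie in an apartment. So there are root vectors $e_\alpha$ which, with a basis of a Cartan subalgebra, form a $v$-orthogonal basis of $\mathfrak l\cap\End(M)$, and $v(e_{-\alpha})=-v(e_\alpha)$. Moreover, a basis of $\mathfrak l\cap\End(VM)$ is obtained by multiplying $e_\alpha$ by $p$ and $e_{-\alpha}$ by $p^{-1}$, for each root $\alpha$ occurring in $T'$.

Conjugation by $V$ preserves $v$ and maps the first lattice onto the second. If $P(x)=\sum x^{v(e_\alpha)}$, summed over the roots in $T'$, we obtain
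$$P(x)+P(x^{-1})=xP(x)+x^{-1}P(x^{-1}),$$
that is, $P(x)=x^{-1}P(x^{-1})$. The exponents are therefore symmetric about $-1/2$, and at most half of them are non-negative. These are exactly the directions in $T'$ tangent to the cell.
\end{proof}

\section{Passing to characteristic zero}

Let $\cM$ be the moduli scheme over $\Z[1/6]$ of smooth genus-$g$ curves with a level-$3$ structure, and let $\mathcal P\to\cM$ be the bundle of symplectic frames of $H$. The connection defines a foliation on $\mathcal P(\CC)$, whose leaves are the flat frames. Fix a type of self-dual flag, and a locally closed subscheme $W\subseteq\mathcal P$ stable under the corresponding parabolic subgroup. The next lemma is a form of the jet argument of \cite{uy}.

\begin{lem}\label{lem:limit}
Suppose that for infinitely many $p$ there is a smooth $e$-dimensional variety $Z_p$ over $\Fbar_p$, unramified over $\cM$, with a horizontal flag whose adapted frames lie in $W$. Then $W(\CC)$ meets a leaf in an analytic set of dimension at least $e$.
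\end{lem}

\begin{proof}
Let $k_p$ be an algebraic closure of the function field of $Z_p$, and view the generic point as a point $z_p\in Z_p(k_p)$. Choose \'etale coordinates $t_1,\dots,t_e$ on $Z_p\otimes k_p$ centered at $z_p$, and a local symplectic frame $s$ adapted to the flag. Put
$$s^\flat=\sum_{|\alpha|<p}\frac{(-t)^\alpha}{\alpha!}\nabla^\alpha s .$$
This frame is horizontal modulo $(t)^{p-1}$. It is therefore symplectic modulo $(t)^p$, and it is still adapted because the flag is $\nabla$-stable. So it defines a point of $W$ with values in $k_p[t]/(t)^p$.

A non-principal ultraproduct of the $k_p$ is algebraically closed, of characteristic zero, and of the cardinality of the continuum. We identify it with $\CC$. Taking the limit of each Taylor coefficient gives a horizontal map $\mathrm{Spec}\,\CC[[t_1,\dots,t_e]]\to W$, which is unramified over $\cM$. It factors through the completion of the intersection of $W(\CC)$ with a leaf, so that intersection has dimension at least $e$.
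\end{proof}

By the \textit{monodromy group} of a family, we mean the identity component of the Zariski closure of its monodromy on $H^1$. We use the Ax-Schanuel theorem in the following form.

\begin{thm}\label{thm:as}
Consider a polarized abelian scheme over a smooth irreducible complex variety $Y$, with monodromy group $G$. Let $\Omega$ be the Zariski closure of a leaf $\mathcal L$ in the frame bundle; it has dimension $\dim Y+\dim G$. Let $W\subseteq\Omega$ be an algebraic subvariety, and $\mathcal U$ a component of $W\cap\mathcal L$ with
$$\dim W<\dim\mathcal U+\dim G.$$
Then the image of $\mathcal U$ lies in a subvariety of $Y$ with strictly smaller monodromy group.
\end{thm}

\begin{proof}
See \cite{bakkertsimerman}, Theorem 1.1, and also \cite{bcfn}. These extend the theorem of \cite{mpt}.
\end{proof}

For a curve $C$, write $R=H^0(C,K_C)$ and let
$$\mu:\Sym^2R\to H^0(C,2K_C)$$
be the multiplication map, which is the codifferential of $j$. Put $I_2=\ker\mu$. For non-zero subspaces $U_1,U_2\subseteq R$, comparing vanishing orders at a point gives
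\begin{equation}\label{eq:hopf}
\dim U_1U_2\geq\dim U_1+\dim U_2-1 .
\end{equation}
For loci of Jacobians with extra endomorphisms, the following bound is due to \cite{cgt}.

\begin{lem}\label{lem:small}
Let $Y\subseteq\cM_\CC$ be an irreducible subvariety whose monodromy group $G$ is not $\Sp_{2g}$. Then $\dim Y\leq2g-2$. If $Y$ is contained in the hyperelliptic locus, then $\dim Y\leq g$.
\end{lem}

\begin{proof}
Work at a general point of $Y$. By \cite{andre}, the group $G$ is semisimple and normalized by the Hodge cocharacter, and the tangent space of $Y$ maps into $\mathfrak p=\mathrm{Lie}(G)^{-1,1}$. Let $\mathfrak h$ be the ideal of $\mathrm{Lie}(G)_\CC$ generated by $\mathfrak p$. Then $H^1(C,\CC)$ is a semisimple module for $\mathfrak h$ together with the Hodge cocharacter.

Assume that it is reducible. Then it is an orthogonal sum of two non-zero submodules, or a sum of two Lagrangian submodules. Accordingly, $R=U_1\oplus U_2$. In the first case, both $U_i$ are non-zero and $U_1U_2$ is conormal to $Y$. In the second case, $U_1^2$ and $U_2^2$ are conormal to $Y$. By \eqref{eq:hopf}, the conormal space meets the image of $\mu$ in dimension at least $g-1$. This gives the first bound. It also gives the second, since on the hyperelliptic locus the image of $\mu$ is the $(2g-1)$-dimensional cotangent space of that locus.

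Assume that it is irreducible. As the cocharacter has only two weights, $\mathfrak h$ is simple and the representation occurs in Satake's list; see \cite{deligne}, Section 1.3. Apart from the standard representation of $\mathfrak{sp}_{2g}$, the symplectic ones are of two kinds. The first is $\bigwedge^r\CC^{2r}$ with $r\geq3$ odd, where $\dim\mathfrak p=2r-1$. The second consists of spin or half-spin representations of $\mathfrak{so}_{n+2}$ with $n\geq9$, where $\dim\mathfrak p=n$. In both cases, $\dim Y\leq\dim\mathfrak p\leq g$.
\end{proof}

Since $\cM_\CC$ has monodromy group $\Sp_{2g}$, combining the three statements gives the following.

\begin{cor}\label{cor:transfer}
In the situation of Lemma \ref{lem:limit}, if $W_\CC$ has codimension at least $c$ in $\mathcal P_\CC$, then
$$e\leq\max\{3g-3-c,\ 2g-2\}.$$
\end{cor}

\section{Strata of small codimension}

We start with the Ekedahl-Oort strata. By Lemma \ref{lem:eo}, the map $j$ is transversal at $C$ to the stratum of its Jacobian if and only if $\mu$ is injective on $Q_\Phi$, where $\Phi$ is the canonical filtration. So the next result may be viewed as an analog of the Gieseker-Petri theorem.

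\begin{thm}\label{thm:petri}
For every $g\geq2$ and all sufficiently large $p$, the locus in $\cM_g$ where $j$ is not transversal to the Ekedahl-Oort stratification has codimension at least $g-1$.
\end{thm}

\begin{proof}
Suppose not. There are finitely many Ekedahl-Oort types. So for infinitely many $p$, this locus contains a smooth variety $Z_p$ of a fixed dimension $e\geq2g-1$ and a fixed type, say of codimension $c$.

Let $W_0\subseteq\mathcal P$ be the locus of frames whose associated flag $\Phi$ has the relative position to $E$ prescribed by that type. It has codimension $c$, and $Q_\Phi$ is a vector bundle of rank $c$ on it. Let $W\subseteq W_0$ be the determinantal locus where $Q_\Phi\cap I_2\neq0$. By Corollary \ref{cor:transfer}, it suffices to show that $W_\CC$ has codimension at least $g-1$ in $\mathcal P_\CC$.

Fix a complex curve $C$. Through a Levi subgroup of the stabilizer of $E$, the group $\GL(R)$ acts on the fiber of $W_0$, and $Q_{\gamma\Phi}=\gamma Q_\Phi$. Let $q\in\Sym^2R$ be non-zero. If $\gamma q=\sum\omega_i^2$ with the $\omega_i$ linearly independent, then the differential of $\gamma\mapsto\mu(\gamma q)$ has image $\sum\omega_iR$. This image has dimension at least $g$. Hence
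$$\{\gamma\in\GL(R):\gamma q\in I_2\}$$
has codimension at least $g$. Letting $q$ run over $\PP(Q_\Phi)$, we see that $W$ meets every orbit in codimension at least $g-(c-1)$. Its codimension in $\mathcal P_\CC$ is thus at least $g+1$.
\end{proof}

\begin{thm}\label{thm:dim}
For every $g\geq2$ and all sufficiently large $p$, the following holds. If $\sigma$ is a Newton or an Ekedahl-Oort stratum and $Z$ is an irreducible component of $j^{-1}(\sigma)$, then
$$\min\{c(\sigma),g-1\}\leq\codim_{\cM_g}Z\leq c(\sigma).$$
In particular, $Z$ has the expected dimension if $c(\sigma)\leq g-1$.
\end{thm}

\begin{proof}
Only the first inequality needs a proof. Suppose that it fails for infinitely many $p$. We may assume that the type of $\sigma$ and the dimension $e$ of the offending component do not depend on $p$. Then $e>3g-3-c(\sigma)$ and $e>2g-2$.

By Lemma \ref{lem:eo} or Proposition \ref{prop:np}, a variety \'etale over the smooth locus of this component carries a horizontal flag whose cell has codimension at least $c(\sigma)$. We may assume that the relative position does not depend on $p$ either. The frames with that relative position form a subscheme $W\subseteq\mathcal P$ of codimension at least $c(\sigma)$. This contradicts Corollary \ref{cor:transfer}.
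\end{proof}

In the next two corollaries, $p$ is large enough for both theorems.

\begin{cor}\label{cor:deform}
Let $\sigma$ be a Newton or an Ekedahl-Oort stratum with $c(\sigma)\leq g-2$. Then $j^{-1}(\sigma)$ is dense in $j^{-1}(\overline\sigma)$. In the Newton case, every smooth curve whose polygon lies on or above that of $\sigma$ deforms to a smooth curve with the polygon of $\sigma$.
\end{cor}

\begin{proof}
A component of $j^{-1}(\overline\sigma)$ has codimension at most $c(\sigma)$. If $\sigma'$ is the stratum of its generic point, Theorem \ref{thm:dim} gives $c(\sigma')\leq c(\sigma)$. All strata in $\overline\sigma$ other than $\sigma$ have larger codimension, so $\sigma'=\sigma$. The last claim uses the description of $\overline\sigma$ in \cite{oortNP}.
\end{proof}

\begin{cor}
If $a(a+1)/2\leq g-3$, the subscheme of $\cM_g$ of curves with $a$-number at least $a$ is normal, Cohen-Macaulay, and pure of codimension $a(a+1)/2$.
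\end{cor}

\begin{proof}
The corresponding subscheme of $\cA_g$ is the preimage of a Schubert stratum under the smooth map to the stack of symplectic $F$-zips; see \cite{wedhorn} and \cite{zhang}. It is therefore normal and Cohen-Macaulay. By Theorem \ref{thm:dim}, its preimage in $\cM_g$ has the same codimension, and so it is Cohen-Macaulay. By Theorem \ref{thm:petri}, the map from $\cM_g$ to the stack of $F$-zips is smooth outside codimension $g-1$. The preimage is thus normal outside a subset of codimension two, and Serre's criterion applies.
\end{proof}

The range in Theorem \ref{thm:dim} is asymptotically the best possible. Covers have been used to produce unlikely intersections before; see for example \cite{km}.

\begin{exmp}\label{ex:sharp}
Let $g$ be large, let $h$ be the least integer greater than $7+\sqrt{4g+29}$, and take any prime $p\equiv-1 \pmod{2h+1}$. The curve
$$D:\ y^2=x^{2h+1}+1$$
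is superspecial of genus $h$. Its double covers of genus $g$ have $2g-4h+2$ branch points, so they form a locus of codimension $g+4h-5$ in $\cM_g$.

The $p$-divisible group of $D$ is a direct factor of that of each cover. So the covers have $a$-number at least $h$, and slope $1/2$ with multiplicity at least $2h$. Every Newton or Ekedahl-Oort stratum containing one of them therefore has codimension at least $\lfloor(h+1)^2/4\rfloor$, which exceeds $g+4h-5$. For a set of primes of positive density, both stratifications thus have a component of larger than expected dimension whose codimension is at most $g+8\sqrt g+O(1)$.
\end{exmp}

\section{Supersingular curves of genus at most six}
\label{sec:ss}

For $g=4,5,6$, the expected dimension of $j^{-1}(\cS_g)$ is
$$3g-3-\lfloor(g+1)^2/4\rfloor=3.$$
Suppose that for one of these $g$ and infinitely many $p$, there is a component $Z_p$ of a fixed dimension $e\geq4$. The proof of Lemma \ref{lem:limit} gives an $e$-dimensional formal germ in $\cM_\CC$, which does not depend on any flag. Let $Y$ be its Zariski closure and $G$ the monodromy group of $Y$.

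The geometric generic Jacobian over $Y$ is isogenous to $A_0\times\prod A_i^{m_i}$. Here $A_0$ is constant, and the other $A_i$ are simple, non-constant, and pairwise non-isogenous. Let $n_i$ be the dimension of the PEL domain defined by the endomorphisms and the polarization of $A_i$. Put
$$s_i=\begin{cases}\lfloor(\dim A_i)^2/4\rfloor&\text{if }\End(A_i)=\Z,\\ \lfloor n_i/2\rfloor&\text{otherwise.}\end{cases}$$
We call a set of factors \textit{full} if $G(\CC)$ acts transitively on the product of the compact duals of their domains.

\begin{lem}\label{lem:key}
On the germ, the period map of $A_i$ takes values in an algebraic variety of dimension at most $s_i$. For a full set $I$ of factors, we have
\begin{equation}\label{eq:key}
\dim Y\geq e+\sum_{i\in I}(n_i-s_i).
\end{equation}
\end{lem}

\begin{proof}
The generic endomorphisms over $Y$ specialize to the Jacobian at the center of the germ. Being of finite presentation, they come from endomorphisms of the Jacobians at the points $z_p$, for all $p$ in a set belonging to the ultrafilter. As $z_p$ is a geometric generic point, these extend over a variety \'etale over $Z_p$. They cut out supersingular abelian schemes corresponding to the $A_i$. For large $p$, the polarizations have degree prime to $p$, and the orders that act are separable at $p$.

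Apply Proposition \ref{prop:np} or Lemma \ref{lem:pel} to these, and pass to the limit as in Lemma \ref{lem:limit}. The period map of $A_i$ then lies in the intersection of the compact dual with a Schubert cell. The tangent space of that intersection at the center has dimension at most $s_i$. This proves the first claim.

For $i\in I$, these conditions define a subvariety of codimension at least $\sum_{i\in I}(n_i-s_i)$ in the variety $\Omega$ attached to the smooth locus of $Y$. It meets a leaf in an analytic component of dimension at least $e$ whose image is Zariski dense in $Y$. Now Theorem \ref{thm:as} gives \eqref{eq:key}.
\end{proof}

\begin{lem}\label{lem:list}
One of the following holds, where the listed groups describe a full set of factors:
\begin{enumerate}
\item[(a)] there is a factor with group $\Sp_8$, $\Sp_{10}$ or $\Sp_{12}$;
\item[(b)] there are two threefold factors with group $\Sp_6$;
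\item[(c)] there is a sixfold with real multiplication and group $\Sp_6^2$;
\item[(d)] there is a sixfold with group $\Sp_4^3$, or a fourfold with group $\Sp_4^2$ together with a surface with group $\Sp_4$ or $\mathrm{SL}_2^2$;
\item[(e)] there is a sixfold with group $\SU(3,3)$ or $\SU(4,2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_i$ be the dimension of the Zariski closure of the period image of $A_i$ on the germ. Then $e\leq\sum e_i$, and $e_i\leq s_i$ by Lemma \ref{lem:key}. By Albert's classification, for $\dim A_i=1,\dots,6$ we have
\begin{equation}\label{eq:small}
e_i\leq0,\ 1,\ 1,\ 2,\ 3,\ 3
\end{equation}
respectively, except possibly for these PEL types:
$$\begin{array}{c|c|cc|c|ccccc}
\dim A_i&3&4&4&5&6&6&6&6&6\\
\text{group}&\Sp_6&\Sp_8&\Sp_4^2&\Sp_{10}&\Sp_{12}&\Sp_6^2&\Sp_4^3&\SU(3,3)&\SU(4,2)\\
n_i&6&10&6&15&21&12&9&9&8\\
s_i&2&4&3&6&9&6&4&4&4
\end{array}$$

Consider one of these types. The Hodge group of $A_i$ acts irreducibly on each eigenspace of the endomorphism field. By Satake's list \cite{deligne}, either its derived group is the one in the table, or its domain has dimension at most $1$ when $\dim A_i\leq5$ and at most $3$ when $\dim A_i=6$. (The subgroup $\Sp_6\subset\SU(3,3)$ does not occur, because it has a larger commutant.) In the second case, \eqref{eq:small} still holds. In the first case, the monodromy group is a non-trivial normal $\Q$-subgroup by \cite{andre}, so it is the whole group and the factor is full. Factors of dimension at most two are always full.

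Since $\sum e_i\geq4$ and $g\leq6$, only the listed combinations remain. In (b) and (d), the factors are jointly full by Goursat's lemma. Indeed, a link between two simple factors would identify their standard representations compatibly with the Hodge cocharacter, and so give an extra homomorphism.
\end{proof}

\begin{thm}\label{thm:ss}
Let $g\in\{4,5,6\}$. For all sufficiently large $p$, every irreducible component of the supersingular locus of $\cM_g$ has dimension three.
\end{thm}

\begin{proof}
We exclude the cases of Lemma \ref{lem:list}. If $G=\Sp_{2g}$, then \eqref{eq:key} and $\dim Y\leq3g-3$ give $e\leq3$. Otherwise, Lemma \ref{lem:small} gives $\dim Y\leq2g-2\leq10$. A factor with group $\Sp_{10}$ would give $\dim Y\geq13$, and (b) would give $\dim Y\geq12$. A factor with group $\Sp_8$ gives $\dim Y\geq10$. So from now on $g=6$.

In all remaining cases, \eqref{eq:key} gives $\dim Y\geq8$. By Lemma \ref{lem:small}, the general curve $C$ of $Y$ is not hyperelliptic. We view the tangent space $T$ of $Y$ at $C$ as a space of symmetric forms on $R$ annihilating the six-dimensional space $I_2$. By the Enriques-Petri theorem \cite{acgh}, the base locus $X\subset\PP^5$ of $I_2$ is one of the following:
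\begin{itemize}
\item the curve $C$ itself;
\item a smooth scroll whose rulings cut out a trigonal pencil $|L|$;
\item the Veronese surface.
\end{itemize}
Every rank one element of $T$ gives a point of $X$. In the trigonal case, the pencil deforms along $Y$. Hence $T$ annihilates
\begin{equation}\label{eq:trig}
\rho\cdot H^0(K_C-2L)\subseteq H^0(2K_C),
\end{equation}
where $\rho$ is the section defining the ramification divisor of the pencil; see \cite{acg}, Chapter XXI.

\textit{The case $\Sp_8$.} A further non-constant factor would have dimension at most two, would be jointly full with the first, and would give $\dim Y\geq11$. So there is none, and $T$ is the whole space of symmetric forms on a four-dimensional quotient of $R$. Then $X$ contains a $\PP^3$, which is impossible.

\textit{Case} (c). Here $\dim Y=10$. Write $R=U_1\oplus U_2$ for the eigenspaces of the real multiplication. The conormal space of $Y$ has dimension five and contains $U_1U_2$. By \eqref{eq:hopf}, it equals $U_1U_2$.

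Equality in \eqref{eq:hopf}, for spaces of dimension at least two, forces them to be geometric progressions with a common ratio \cite{bsz}. So $U_i=\omega_i\langle1,x,x^2\rangle$ for some function $x$. The six quadrics defining the corresponding scroll span $I_2$. Hence $C$ is trigonal, $x$ defines the pencil, and $H^0(K_C-2L)$ is identified with $\langle\omega_1,\omega_2\rangle$. The space \eqref{eq:trig} must lie in $U_1U_2\subset\omega_1\omega_2\,\CC(x)$. It follows that $\omega_1/\omega_2\in\CC(x)$. The canonical map then factors through $x$, a contradiction.

\textit{Case} (d). By \eqref{eq:key}, $\dim Y$ equals $\sum n_i$, so $T$ is the whole tangent space of the domain. Two of the $\Sp_4$ factors give disjoint lines in $X$, and $T$ contains all symmetric forms supported on either line. Thus $X$ is a scroll, and both lines are rulings. The sections in \eqref{eq:trig} therefore vanish on two distinct divisors of $|L|$.

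At a point of multiplicity $m$ in such a divisor, $\rho$ vanishes to order $m-1$. So each of the two divisors contains a base point of $|K_C-2L|$. This system has degree four and positive dimension, and $C$ is not hyperelliptic, so it has at most one base point. We have reached a contradiction.

\textit{Case} (e). Again $T$ is the whole tangent space of the domain. For the eigenspace decomposition $R=U_1\oplus U_2$, we get
$$I_2\subseteq\Sym^2U_1\oplus\Sym^2U_2\quad\text{and}\quad\dim(U_1^2+U_2^2)=15-\dim T\leq7 .$$
The involution $\iota$ of $R$ equal to $1$ on $U_1$ and to $-1$ on $U_2$ acts trivially on $I_2$, so it preserves $X$.

If $X=C$, then $\iota$ induces an involution of $C$ with quotient of genus $h\in\{2,3\}$. By Noether's theorem, $U_1^2+U_2^2$ is the space of invariant quadratic differentials. That space has dimension $11-h\geq8$, a contradiction.

If $X$ is the Veronese surface, then $\mathrm{PGL}_3$ acts faithfully on $\PP(I_2)$. So $\iota$ would be a scalar, which it is not.

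If $X$ is a scroll with ruling class $\ell$, then $R$ is spanned by products of elements of $H^0(X,\ell)$ and $H^0(X,\cO(1)-\ell)$, which have dimensions two and four. Moreover,
$$I_2={\textstyle\bigwedge^2}H^0(X,\ell)\otimes{\textstyle\bigwedge^2}H^0(X,\cO(1)-\ell).$$
As $\iota$ is trivial on $I_2$, it acts on the four-dimensional space by a scalar, which we may normalize to $1$. Its eigenvalues on $H^0(X,\ell)$ are then $1$ and $-1$. So it acts on $I_2$ by $-1$, a contradiction.

Hence $e\leq3$ for all large $p$. The opposite inequality holds because $\cA_g$ is smooth.
\end{proof}

\begin{rem}
The expected dimension of the supersingular locus is $2$ for $g=7$, it is $1$ for $g=8$, and it is negative afterwards. Lemma \ref{lem:key} holds in every genus. It shows that larger families in infinitely many characteristics must come from subvarieties of $\cM_g(\CC)$ that are unusually large inside a Shimura variety. For $g\geq9$, excluding them would include excluding certain Shimura surfaces from the Torelli locus, a part of the Coleman-Oort problem; compare \cite{chen}. We do not know whether $j^{-1}(\cS_g)$ is finite for all $g\geq9$ and large $p$, nor whether Theorem \ref{thm:dim} holds for every $p$.
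\end{rem}

\end{document}
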